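\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{ext}{Theorem}
\renewcommand{\theext}{\Alph{ext}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}

\title{The crossover exponent for self-avoiding walks\\ adsorbing at a penetrable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A self-avoiding walk at a penetrable surface may cross the surface freely, and gains a weight $e^{\alpha}$ at each visit. Scaling theory predicts that its adsorption transition has crossover exponent $\phi=1-\nu$, where $\nu$ is the size exponent. We prove this on the honeycomb lattice. For a straight line the excess free energy is $\alpha^{4+o(1)}$ and the density of visits is $\alpha^{3+o(1)}$ as $\alpha\downarrow0$, so that $\phi=1/4$. More generally, $\phi=(3d-2)/4$ for every connected regular surface of dimension $d\in[1,2)$. The proof starts from recent estimates for walks without a surface. Its main step shows that a walk can be cut into independent parts at the cost of an arbitrarily small power of its length per cut.
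\end{abstract}

\section{Introduction}

Self-avoiding walks (SAWs) are the standard lattice description of a polymer in a good solvent. We work on the honeycomb lattice, where the number $c_n$ of walks of length $n$ from a given point has growth constant $\mu=\sqrt{2+\sqrt2}$~\cite{DCS}.

To model adsorption, fix a set $\Sigma$ of vertices, the \emph{surface}, and let $K(\omega)$ be the number of vertices of the walk $\omega$ which lie in $\Sigma$. The partition function is
\[
Z_n(\alpha)=\sum_{\omega}e^{\alpha K(\omega)},
\]
summed over SAWs of length $n$ with a fixed starting point. The free energy and the density of visits are
\[
f(\alpha)=\lim_{n\to\infty}\frac1n\log Z_n(\alpha),\qquad
\rho(\alpha)=\lim_{n\to\infty}\frac1n\frac{\partial}{\partial\alpha}\log Z_n(\alpha).
\]
We will allow irregular surfaces, for which we do not claim that these limits exist. Every statement we prove about $f$ and $\rho$ holds for both the upper and the lower limit.

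The polymer is \emph{adsorbed} when $f(\alpha)>\log\mu$, which happens for $\alpha$ above a critical value $\alpha_{\rm c}$. The \emph{crossover exponent} $\phi$ is defined by
\[
f(\alpha)-\log\mu=(\alpha-\alpha_{\rm c})^{1/\phi+o(1)}\qquad\text{as }\alpha\downarrow\alpha_{\rm c}.
\]
It measures the order of the transition. A first-order transition has $\phi=1$, and smaller values of $\phi$ correspond to smoother transitions.

\subsection{Earlier results}

Exact values of $\phi$ have come mainly from restricted classes of walks, most of them directed. Beaton and Iliev~\cite{BI} solved a non-directed class, the 2-sided prudent walks, and found strong evidence for a first-order transition. They conjectured that the order of an adsorption transition is governed by the size of the walk in the absence of any attraction. For unrestricted SAWs there are two classical settings, both treated by Hammersley, Torrie and Whittington~\cite{HTW}.

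\begin{itemize}
\item {\bf Impenetrable surfaces.} The walk is confined to one side of $\Sigma$, as in~\cite{BI}. On the honeycomb lattice the critical point is known exactly~\cite{BBDDG}. The prediction $\phi=1/2$ comes from conformal field theory~\cite{BEG}.
\item {\bf Penetrable surfaces.} The walk is not confined. Here one expects $\alpha_{\rm c}=0$ (see~\cite{HTW,Madras}), and the link between size and order should be an exact identity,
\begin{equation}\label{eq:pred}
\phi=1-\nu,
\end{equation}
where $n^\nu$ is the size of a free walk of length $n$. This relation goes back to de Gennes~\cite{deGennes} and to Bray and Moore~\cite{BM}. For a surface of dimension $d$ in the plane it becomes $\phi=1-(2-d)\nu$; see Bouchaud and Vannimenus~\cite{BV}.
\end{itemize}

Nienhuis~\cite{Nienhuis} predicted that $\nu=3/4$ in two dimensions. For the diameter of honeycomb walks this was established in a series of preprints by OpenAI~\cite{Strip,Mass,Renewal}, and our results depend on that work. The statements we use are collected in the Appendix. None of them involves a surface interaction.

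\subsection{Penetrable surfaces}

We call a non-empty set $\Sigma$ of vertices a \emph{surface of dimension $d$} if there is a constant $C$ such that
\begin{itemize}
\item every disc of radius $r\ge1$ centred on $\Sigma$ contains between $r^d/C$ and $Cr^d$ points of $\Sigma$, and
\item any two points of $\Sigma$ are joined by a chain of points of $\Sigma$ with steps of length at most $C$.
\end{itemize}
The vertices within distance 1 of a straight line, of any slope, form a surface of dimension 1. Unbounded Koch curves and Sierpi\'nski gaskets give other examples. From now on $\Sigma$ is a penetrable surface of dimension $d\in[1,2)$, and
\[
\phi=1-\tfrac34(2-d)=\frac{3d-2}{4}.
\]
Our main result, Theorem~\ref{thm:main}, is that $\alpha_{\rm c}=0$ and
\begin{equation}\label{eq:main}
f(\alpha)-\log\mu=\alpha^{1/\phi+o(1)},\qquad \rho(\alpha)=\alpha^{1/\phi-1+o(1)}\qquad\text{as }\alpha\downarrow0.
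\end{equation}
In particular~\eqref{eq:pred} holds. To our knowledge, no adsorption crossover exponent has previously been determined rigorously for unrestricted SAWs on a two-dimensional lattice.

Once $\nu$ is known, the lower bound on $f$ follows by averaging over translations of the walk. The difficulty is the upper bound. A walk of length $n$ and diameter $n^{3/4}$ visits a typical line through its hull about $n^{1/4}$ times. However, the mass estimates of~\cite{Mass} do not prevent it from visiting one particular line about $n^{3/4}$ times. If such walks had probability $n^{-100}$, the weight $e^{\alpha K}$ would select them and change the exponent. We must therefore show that an excess of visits is rarer than every power of $n$. This is Theorem~\ref{thm:visits}.

To prove it, we show that every long stretch of a walk contains a bridge made of many irreducible pieces. We cut the walk inside such bridges and forget the mutual avoidance of the parts, which turns out to cost very little. The parts are then displaced independently, and are unlikely all to line up with $\Sigma$.

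The use of irreducible bridges is due to Kesten~\cite{Kesten}. Cutting a walk at its turning points goes back to Hammersley and Welsh~\cite{HW}; see also~\cite{DCH}. Avoidance estimates for adjacent bridges, and their use along a sequence of turns, are central to~\cite{Mass}, while~\cite{Renewal} contains local estimates for bridge displacements. Lemmas~\ref{lem:spread} and~\ref{lem:turn} are versions of these ideas, proved here in the form we need. The cutting estimates (Lemma~\ref{lem:graft} and Proposition~\ref{prop:two}) are what allow us to treat a surface.

\section{Bridges}\label{sec:bridges}

We realise the honeycomb lattice as the dual of the tiling by equilateral triangles of side 1, with one family of tiling lines horizontal. As in~\cite{DCS}, walks start and end at midpoints of edges, and the length $|\omega|$ is the number of vertices visited. This convention changes partition functions only by bounded factors. The \emph{span} of a walk is its vertical extent.

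Put $x=1/\mu$. The \emph{mass} of a set of walks with a common starting point is the sum of $x^{|\omega|}$ over the set. Weights multiply under concatenation. Let $S(r)$ be the mass of all walks of diameter at most $r$. By Theorem~\ref{ext:mass} and the submultiplicativity of $c_n$,
\begin{equation}\label{eq:poly}
S(r)\le C(1+r)^{C},\qquad 1\le x^nc_n\le Cn^{C}.
\end{equation}
Here and below, $c$ and $C$ are positive constants which may change from line to line.

A set of walks depending on a parameter $N$ is \emph{negligible} if its mass is $O(N^{-A})$ for every $A$. We will often use the following consequence of~\eqref{eq:poly}. Among walks of diameter $O(N)$, those containing a translate of a member of a negligible set are again negligible. Indeed, the parts before and after that subwalk have only polynomial mass.

A \emph{port} is a mid-edge on a horizontal tiling line. All ports are translates of one another. A \emph{half-plane walk} starts at a port and has all its vertices above that port. A \emph{bridge} joins two ports and has all its vertices strictly between their heights; it may go up or down. Cutting a bridge at each horizontal tiling line which it crosses exactly once splits it into irreducible bridges, which we call its \emph{pieces}. A \emph{$k$-bridge} is a bridge with exactly $k$ pieces. Bridges across the other two families of tiling lines are defined by rotation, and are meant only where we say so.

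By Theorem~\ref{ext:renewal}, the weights of the upward irreducible bridges form a probability law. So the $k$-bridges in a given direction have mass 1, and are distributed as $k$ independent pieces. This law is preserved by lattice symmetries and by reversal. Write $V=(X,H)$ for the displacement of a piece and $D$ for its diameter. For large $u$,
\begin{equation}\label{eq:moments}
\begin{aligned}
\E[\min(D,u)]&\le Cu^{1/4}, &\qquad \E[D^2;D\le u]&\le Cu^{5/4},\\
\E[H;D\le u]&\ge cu^{1/4}, &\qquad \E[H^2;D\le u]&\ge cu^{5/4}.
\end{aligned}
\end{equation}
The upper bounds follow by integrating the tail of $D$. For the first lower bound, take $t$ to be a large multiple of $1/u$ in
\[
ct^{3/4}\le \E[1-e^{-tH}]\le t\,\E[H;D\le u]+Cu^{-3/4}.
\]
The second lower bound follows from the first, since $\E[H;H\le\eta u]\le C(\eta u)^{1/4}$ for any fixed $\eta>0$. For independent pieces and large $r,u$, Markov's inequality then gives
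\begin{gather}
\Prob(H_1+\dots+H_k\le r)\le \exp(1-ckr^{-3/4}),\label{eq:short}\\
\Prob\big(D_1+\dots+D_k>r,\ \max_iD_i\le u\big)\le\exp(Cku^{-3/4}-r/u),\label{eq:long}\\
\sum_{k\ge0}\Prob(D_1+\dots+D_k\le r)\ge cr^{3/4}.\label{eq:many}
\end{gather}
It is applied to $\exp(-\sum H_i/r)$, to $\exp(\sum\min(D_i,u)/u)$ and to $\sum\min(D_i,r)$ respectively.

Given $N$ and $\tau>0$, we call a walk \emph{regular} if every non-empty subwalk $\sigma$ satisfies
\begin{equation}\label{eq:reg}
N^{-\tau}|\sigma|^{3/4}\le\spn\sigma\le\diam\sigma\le N^{\tau}|\sigma|^{3/4},
\end{equation}
and if every subwalk $\sigma$ which is a bridge, in any lattice direction, has at most $N^\tau(\diam\sigma)^{3/4}$ pieces. Subwalks of regular walks are regular.

\begin{lem}\label{lem:reg}
For fixed $\tau>0$, the walks of diameter $O(N)$ which are not regular are negligible.
\end{lem}

\begin{proof}
Such walks have length $O(N^2)$. For large $N$, condition~\eqref{eq:reg} is automatic when $|\sigma|\le N^{\tau/2}$. The longer $\sigma$ which violate it are negligible, by~\eqref{eq:poly} and Theorem~\ref{ext:mass} with $\delta=\tau/3$. By~\eqref{eq:short}, the $k$-bridges of diameter less than $(kN^{-\tau})^{4/3}$ have mass at most $\exp(1-cN^\tau)$, and there are only polynomially many $k$ to consider.
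\end{proof}

We also need walks which turn a corner. Take a lattice triangle of odd side $L$, and start at the midpoint of one side. The walks inside the triangle which return to that side have mass at most $A_L$, in the notation of Theorem~\ref{ext:strip}. Comparing the two identities of that theorem, and using symmetry, we obtain
\begin{equation}\label{eq:triangle}
\text{the walks in the triangle which end on a given other side have mass at least } cL^{-1/4}.
\end{equation}

\begin{lem}\label{lem:spread}
As $k\to\infty$, uniformly in $z\in\mathbb R^2$ and $s\ge1$,
\[
\Prob(|V_1+\dots+V_k-z|\le s)\le s^2k^{-8/3+o(1)}.
\]
\end{lem}

\begin{proof}
We first show that pieces move sideways, in the sense that
\begin{equation}\label{eq:side}
\E[X^2;D\le u]\ge u^{5/4-o(1)}.
\end{equation}
Let $r$ be large and let $\mathbf e=(\sqrt3/2,1/2)$, which is normal to one family of tiling lines. We concatenate three walks.

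\begin{itemize}
\item {\bf The first part} lies in an upward-pointing lattice triangle of odd side $L\in[r,2r]$, and runs from the base to the midpoint of the right side. We translate it to start at a fixed port. It rises by $\sqrt3L/4>2r/5$, so it determines $L$. By~\eqref{eq:triangle} and reversal, these walks have mass at least $cr^{3/4}$.

\item {\bf The second part} is a bridge in direction $\mathbf e$. It advances by between $199r$ and $301r$, and stays within $r/10$ of the ray in direction $\mathbf e$ from its start. To estimate the mass, take $k$ pieces conditioned to have $D\le\eta r$, where $\eta$ is a small constant. Each has mean displacement $\bar h\mathbf e$, with $\bar h\asymp(\eta r)^{1/4}$ by~\eqref{eq:moments}. For $200r\le k\bar h\le300r$ the total variance is at most $C\eta r^2$, so by Kolmogorov's inequality the requirements hold with conditional probability at least $1/2$. The conditioning event has probability at least $c(\eta)>0$. Summing over $k$ gives mass at least $cr^{3/4}$.

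\item {\bf The third part} is a walk of the first kind, rotated by $180^\circ$ and reversed.
\end{itemize}

The parts are separated by two tiling lines normal to $\mathbf e$. Since the first and third parts each rise by more than $2r/5$ and have diameter at most $2r$, the result is an upward bridge. Its diameter is at most $400r$ and its horizontal displacement is at least $r$.

In the resulting walk, the possible positions of the two junctions are endpoints of pieces of a single bridge in direction $\mathbf e$. So a regular walk (with $N=r$) arises at most $Cr^{3/2+2\tau}$ times, and any walk arises at most polynomially often. By Lemma~\ref{lem:reg}, the regular bridges obtained have mass at least $cr^{3/4-2\tau}$. Each has at most $\bar k=Cr^{3/4+\tau}$ pieces. The law of $(X,H,D)$ is invariant under $X\mapsto-X$, so Chebyshev's inequality gives
\[
cr^{3/4-2\tau}\le\sum_{k\le\bar k}\Prob\Big(\sum_{i\le k}X_i\mathbf 1_{D_i\le400r}\ge r\Big)\le\frac{\bar k^2}{r^2}\,\E[X^2;D\le400r].
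\]
As $\tau$ is arbitrary, this proves~\eqref{eq:side}.

Now let $\psi$ be the characteristic function of $V$. Then $1-|\psi(t)|^2=\E[1-\cos(t\cdot(V-V'))]$, where $V'$ is an independent copy of $V$. Restrict $V'$ to one fixed value, and $V$ to the event $D\le1/|t|$. As $t\to0$ this gives
\[
1-|\psi(t)|^2\ge c\,\E[(t\cdot V)^2;D\le1/|t|]-C|t|^2\ge|t|^{3/4+o(1)}.
\]
The last step uses~\eqref{eq:moments} and~\eqref{eq:side}; the cross term vanishes by symmetry. Esseen's inequality~\cite{Esseen} bounds the probability in the lemma by $Cs^2\int_{|t|\le1/s}|\psi(t)|^k\,dt$. This proves the claim for $s$ above a fixed constant, and hence for all $s\ge1$.
\end{proof}

\section{Cutting walks at bridges}\label{sec:cut}

In this section $\eps>0$ is small and fixed, $\tau=\eps/100$, and $N$ is sufficiently large in terms of $\eps$. Let $U(r)$ be the mass of half-plane walks of diameter at most $r$, including the empty walk, and put
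\[
\Gamma(r)=\frac{U(2r)}{U(rN^{-6\eps})}\ge1.
\]
We will not need the growth exponent of $U$. Since $U$ is non-decreasing and polynomially bounded, $\Gamma$ is at most a small power of $N$ at most scales, and this will be enough.

Let $G_m(r)$ be the mass of half-plane walks of diameter at most $r$ which end with an $m$-bridge, going either up or down. Nothing is assumed about the position of this bridge relative to the rest of the walk. Bridges of diameter at most $r$ already have mass of order $r^{3/4}$. The next lemma says that the much larger class counted by $G_m(r)$ has hardly more.

\begin{lem}\label{lem:graft}
If $N^{10\eps}\le r\le3N$ and $m\ge r^{3/4}N^{-\eps}$, then $G_m(r)\le r^{3/4}\,\Gamma(r)$.
\end{lem}

\begin{proof}
We find many walks with empty space around the endpoint, and attach a small half-plane walk there. Put $s=rN^{-6\eps}$ and $j=\lfloor m/\log^2N\rfloor$. Let $g_k$ be the contribution of regular walks to $G_k(r)$. It is non-increasing in $k$. By Lemma~\ref{lem:reg} we have $G_m(r)\le g_m+1$, so we may assume that $g_m\ge1$.

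\emph{Finding space.} The numbers $g_j,g_{2j},\dots,g_{\lfloor m/j\rfloor j}$ lie between 1 and $N^C$, and there are at least $\log^2N-1$ of them. Hence there is $k\ge1$ with $k+j\le m$ and
\begin{equation}\label{eq:pigeon}
g_{k+j}\ge g_k/2.
\end{equation}
Write each walk counted by $g_{k+j}$, in one chosen way, as a walk $\gamma$ counted by $g_k$ followed by a $j$-bridge. Call the walk \emph{crowded} if its endpoint is within $2s$ of $\gamma$, or within $2s$ of one of the two horizontal lines through the ends of $\gamma$.

By~\eqref{eq:reg} we have $|\gamma|\le(N^\tau r)^{4/3}$, and subwalks of length at most $(N^{-\tau}s)^{4/3}$ have diameter at most $s$. So $\gamma$ is covered by $CN^{8\eps+3\tau}$ discs of radius $s$. The same is true of the set of crowded endpoints within distance $r$ of the start. Given $\gamma$, we sum over the $j$-bridge while ignoring its avoidance of $\gamma$. By Lemma~\ref{lem:spread}, the crowded walks have mass at most
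\[
g_k\cdot CN^{8\eps+3\tau}s^2j^{-8/3+o(1)}\le g_k\,N^{-4\eps/3+3\tau+o(1)}\le g_k/4.
\]
By~\eqref{eq:pigeon}, the uncrowded walks have mass at least $g_{k+j}/2\ge g_m/2$.

\emph{Attaching a walk.} To an uncrowded walk append any half-plane walk of diameter at most $s$, reflected if the final $j$-bridge goes down. The new part is separated from the $j$-bridge by a horizontal line. It is too small to reach $\gamma$ or the boundary of the half-plane. So the result $\omega$ is counted by $U(2r)$.

We now bound the number of possible junctions in a given $\omega$. At each one, the rest of $\omega$ has diameter at most $s$ and stays beyond the horizontal line through the junction. The part before the junction ends with a bridge of height greater than $2s$. Suppose that $\omega$ is heading up at two possible junctions, at times $t<t'$. The bridge ending at $t'$ is too tall to start at or after $t$. Hence the subwalk from $t$ to $t'$ lies below the height at $t'$. It also lies above the height at $t$, so it is a bridge.

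All upward junctions are therefore endpoints of pieces of one bridge of diameter at most $s$, and similarly for downward junctions. A regular $\omega$ thus has at most $2(N^\tau s^{3/4}+1)\le r^{3/4}/8$ possible junctions. Any $\omega$ has at most $CN^2$, so Lemma~\ref{lem:reg} gives
\[
\tfrac12\,g_m\,U(s)\le\tfrac18\,r^{3/4}\,U(2r)+1.
\]
The lemma follows.
\end{proof}

We next estimate the cost of a turn. Take two independent sequences of upward pieces, and concatenate each from the same port. The two walks have the same first vertex $v$. Let $E_k$ be the event that the two $k$-bridges share no vertex other than $v$, and that the first of them has no other vertex at the height of $v$. This is the picture seen on splitting a walk at its first lowest vertex. Let $E_0$ be the certain event, and put
\[
q(k)=\Prob(E_k),\qquad Q(m)=\sum_{k=0}^{m-1}q(k).
\]
Then $q$ is non-increasing, and
\begin{equation}\label{eq:pairs}
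\sum_{0\le k,k'<m}q(\min(k,k'))\le2mQ(m).
\end{equation}

\begin{lem}\label{lem:turn}
As $m\to\infty$, $Q(m)=m^{o(1)}$.
\end{lem}

\begin{proof}
Let $m$ be a power of 2 with $N^{7\eps}\le m\le N^{1/2}$, and put $r=(mN^\eps)^{4/3}$ and $u=rN^{-\eps/2}$. We cover $E_{2m}$ by three cases, according to the diameters of its $4m$ pieces.

\begin{itemize}
\item {\bf Case 1.} The diameters sum to at most $r$. For each $k,k'\in(m,2m]$, join the first $k$ pieces of the first sequence, reversed, to the first $k'$ pieces of the second at $v$. This gives a SAW whose first lowest vertex is $v$, so the two bridges can be recovered from it. Read this walk from its higher end and reflect it in a horizontal line. The result is counted by $G_m(r)$, and arises at most twice. By Lemma~\ref{lem:graft}, this case has probability at most $2G_m(r)/m^2\le2N^\eps\Gamma(r)/m$.

\item {\bf Case 2.} Some diameter exceeds $u$. If this happens at index $i$, then $E_{i-1}$ occurs and is independent of the two $i$th pieces. The probability is at most $2Q(2m)\Prob(D>u)\le CN^{-5\eps/8}Q(2m)/m$.

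\item {\bf Case 3.} The diameters sum to more than $r$, but none exceeds $u$. By~\eqref{eq:long} the probability is at most $\exp(C-N^{\eps/2})$.
\end{itemize}

Hence $mq(2m)\le3N^\eps\Gamma(r)+N^{-\eps/2}Q(2m)$. Since $Q(4m)-Q(2m)\le2mq(2m)\le Q(2m)$, we have both
\begin{equation}\label{eq:Qrec}
Q(4m)\le(1+2N^{-\eps/2})Q(2m)+6N^\eps\Gamma(r)\qquad\text{and}\qquad Q(4m)\le2Q(2m).
\end{equation}

As $m$ varies, each point lies in at most $2+6\eps\log_2N$ of the intervals $[rN^{-6\eps},2r]$. By~\eqref{eq:poly}, the sum of $\log\Gamma(r)$ over all our values of $m$ is therefore at most $C\eps\log^2N$, with $C$ independent of $\eps$. So $\Gamma(r)>N^{\sqrt\eps}$ for at most $C\sqrt\eps\log N$ values of $m$. Use the second bound in~\eqref{eq:Qrec} for these values, and the first bound for all others. Starting from $Q(2m)\le4N^{7\eps}$ at the smallest $m$, we obtain $Q(\lfloor N^{1/2}\rfloor)\le N^{C\sqrt\eps}$. Since $\eps$ is arbitrary, the lemma follows.
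\end{proof}

Let $W_m(r)$ be the mass of walks of diameter at most $r$ which consist of an $m$-bridge, then an arbitrary walk, and then another $m$-bridge. These are the parts into which we will cut a long walk.

\begin{prop}\label{prop:two}
If $N^{10\eps}\le r\le N$ and $m\ge(3r)^{3/4}N^{-\eps}$, then $W_m(r)\le r^{3/4}N^{\eps}\,\Gamma(3r)^2$.
\end{prop}

\begin{proof}
Suppose a lowest vertex of the walk lies in the initial $m$-bridge. That bridge must then go up, and the walk is counted by $G_m(r)$. After reversal, the same applies to the final $m$-bridge. These two cases contribute at most $2G_m(3r)$.

Otherwise split the walk at its first lowest vertex $v$. The lattice has no horizontal edges, so both edges of the walk at $v$ lead upwards. Adding the half-edge below $v$ to each half gives two half-plane walks of diameter at most $r+1$, each ending with an $m$-bridge.

Call a half-plane walk ending with an $m$-bridge \emph{minimal} if it is not an irreducible bridge followed by another such walk. If there is such an initial irreducible bridge then it is unique, since the longer of two candidates would not be irreducible. So every half-plane walk ending with an $m$-bridge is uniquely a sequence of pieces followed by a minimal walk. Let $M$ be the mass of minimal walks of diameter at most $r+1$. Putting pieces in front of these walks, and using~\eqref{eq:many}, gives $G_m(3r)\ge cr^{3/4}M$. By Lemma~\ref{lem:graft}, $M\le C\Gamma(3r)$.

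Decompose the two halves in this way, with $k$ and $k'$ initial pieces. These pieces satisfy $E_{\min(k,k')}$, and each sequence has height at most $2r$. Forget all other avoidance. With $\bar k=\lceil N^\tau r^{3/4}\rceil$, the pairs of sequences with $\max(k,k')\ge\bar k$ have total mass $o(1)$ by~\eqref{eq:short}. So~\eqref{eq:pairs} gives
\[
W_m(r)\le2G_m(3r)+CM^2\big(\bar kQ(\bar k)+1\big).
\]
Lemmas~\ref{lem:graft} and~\ref{lem:turn} complete the proof.
\end{proof}

It remains to show that there are places at which to cut.

\begin{prop}\label{prop:bridges}
Fix a small $\eta>0$ and let $m=\lceil n^{9/16-\eta}\rceil$. The walks of length $n$ which contain no $m$-bridge have mass $O(n^{-A})$ for every $A$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:reg} we may assume that the walk is regular, with parameters $n$ and $\eta/100$. Put $h=n^{3/4-4\eta/5}$.

\emph{The walk has many turns.} Divide it into blocks of length $\lfloor n^{1-\eta}\rfloor$, and group these into runs of $J=\lfloor n^{\eta/2}\rfloor$ blocks, discarding any remainder. By~\eqref{eq:reg}, each block contains two vertices whose heights differ by at least $2h$. Suppose that within some run the height never falls by $h$ or more. Then each block after the first raises the maximum height of the run by at least $h$, so the run has diameter at least $cn^{3/4-3\eta/10}$. But~\eqref{eq:reg} bounds this diameter by $n^{3/4-3\eta/8+\eta/100}$, a contradiction. Hence every run contains a fall by $h$, and similarly a rise by $h$.

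Follow the walk until it is at least $h$ below its running maximum, and let $v_0$ be the first vertex attaining that maximum. Starting again from $v_0$, follow it until it is at least $h$ above its running minimum, and let $v_1$ be the first vertex attaining that minimum. Continue alternately. The number of runs tends to infinity, so for any fixed $p$ and large $n$ we obtain $v_0,\dots,v_{p+1}$.

For $1\le i\le p$, the subwalk from $v_i$ to $v_{i+1}$ stays between the heights of its ends, and reaches its final height only once. Adding a vertical half-edge at each end makes it a bridge of height greater than $h$, which we call a \emph{leg}. All pieces of a leg except the first and last are subwalks of the original walk. So a leg has at most $m+1$ pieces.

\emph{Each turn is costly.} Put $u=n^{3/4-\eta}$, so that $mu^{-3/4}\le2n^{-\eta/4}$ and $h/u=n^{\eta/5}$. By~\eqref{eq:long}, the legs with no piece of diameter greater than $u$ are negligible, and hence so are the walks which have such a leg. In the remaining walks, mark one piece with $D>u$ in each of the $p$ legs.

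At a turn between two legs, let $k$ and $k'$ be the numbers of pieces between the turn and the two marked pieces. Both are at most $m$. Read outwards from the turn, and reflected if the turn is a maximum, these pieces satisfy $E_{\min(k,k')}$. Different turns involve different pieces. Forgetting all other avoidance and using~\eqref{eq:pairs}, we bound the mass by
\[
S(n)^2\,(m+1)^2\big(Cu^{-3/4}\big)^{p}\big(2(m+1)Q(m+1)\big)^{p-1}\le n^{C-p\eta/4+o(1)}.
\]
The last step uses Lemma~\ref{lem:turn}. The constant $C$ in the exponent does not depend on $p$, and $p$ is arbitrary.
\end{proof}

\section{Surface visits}\label{sec:visits}

The next theorem uses only the fact that $\Sigma$ has at most $Cr^d$ points in any disc of radius $r\ge1$. Its constants depend on $\Sigma$ only through this bound.

\begin{thm}\label{thm:visits}
For all $\delta,A>0$, a uniformly random SAW of length $N$ satisfies
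\[
\Prob\big(K\ge N^{\phi+\delta}\big)=O(N^{-A}),
\]
uniformly in its starting point.
\end{thm}

\begin{proof}
By~\eqref{eq:poly} it suffices to show that the walks $\omega$ of length $N$ with $K(\omega)\ge N^{\phi+\delta}$ are negligible. Take $\eps$ small in terms of $\delta$, with $1/\eps$ an integer, and let $\tau=\eps/100$. By Lemma~\ref{lem:reg} we may assume that $\omega$ is regular. By Proposition~\ref{prop:bridges} we may also assume that every subwalk of length $\ell\ge N^{\delta/4}$ contains a bridge with at least $\ell^{9/16-\tau}$ pieces.

\emph{Choosing a scale.} For $0\le i\le1/\eps$ put $n_i=\lfloor N^{i\eps}\rfloor$ and $r_i=N^\tau n_i^{3/4}$. Let $K_i$ be the largest number of visits made by a subwalk of length at most $n_i$, and let
\[
a_i=\log_NK_i-\phi i\eps.
\]
Then $a_0=0$ and $a_{1/\eps}\ge\delta$. Also $K_i\le2N^\eps K_{i-1}$, so that $a_i-a_{i-1}\le\eps$ for large $N$. Looking beyond the last index with $a_i<\delta/2$, we find at least $\delta/(2\eps)$ indices with $a_i\ge\delta/2$ and $a_i\ge a_{i-1}$.

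On the other hand, each point lies in at most 10 of the intervals $[3r_iN^{-6\eps},6r_i]$. Hence $\sum_i\log\Gamma(3r_i)\le C\log N$, with $C$ independent of $\eps$. So at most $C/\sqrt\eps$ indices have $\Gamma(3r_i)>N^{\sqrt\eps}$. For small $\eps$ there is therefore an index $i$ such that
\begin{equation}\label{eq:scale}
K_i\ge n_i^\phi N^{\delta/2},\qquad K_{i-1}\le N^{-\phi\eps}K_i,\qquad\Gamma(3r_i)\le N^{\sqrt\eps}.
\end{equation}
There are boundedly many indices, so we fix $i$ and consider only walks satisfying~\eqref{eq:scale}. Write
\[
n=n_i,\qquad r=r_i,\qquad m=\lceil(3r)^{3/4}N^{-\eps}\rceil,\qquad\kappa=\tfrac14n^\phi N^{\delta/2-\eps}.
\]
Since $n\ge K_i\ge N^{\delta/2}$, we have $N^{10\eps}\le r\le N$ and $n_{i-1}\ge N^{\delta/4}$.

\emph{Cutting the walk.} Take a subwalk of length at most $n$ with $K_i$ visits. Its diameter is at most $r$. Divide it into at most $2N^\eps$ blocks of length $n_{i-1}$, the last possibly shorter. Call a block \emph{rich} if it makes at least $K_i/(4N^\eps)\ge\kappa$ visits. The rich blocks make at least $K_i/2$ visits in total, and each makes at most $K_{i-1}$. By~\eqref{eq:scale} there are at least $N^{\phi\eps}/2$ of them.

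Fix an integer $p$ and choose $2p+1$ rich blocks of full length, numbered in order along the walk. Since $n_{i-1}^{9/16-\tau}\ge4m$, each of the $p+1$ odd-numbered blocks contains a $4m$-bridge. In each of these bridges select $m$ consecutive pieces, leaving at least $m$ pieces on either side. This gives at least $m^{p+1}$ different decompositions
\begin{equation}\label{eq:decomp}
\omega=\gamma_0\,\sigma_1\,\gamma_1\,\sigma_2\cdots\sigma_p\,\gamma_p\,\sigma_{p+1}\,\gamma_{p+1}.
\end{equation}
Each $\sigma_j$ is an $m$-bridge of diameter at most $r$. For $1\le j\le p$, the walk $\gamma_j$ is counted by $W_m(r)$ and has length at most $n$. It contains an even-numbered block, so it makes at least $\kappa$ visits.

\emph{Summing over the parts.} We sum over all sequences~\eqref{eq:decomp} with these properties, forgetting avoidance between different parts. Fix everything before $\sigma_j$, and fix $\gamma_j$ up to translation. The position of $\gamma_j$ is then determined by the displacement of $\sigma_j$, which has length at most $r$. Each vertex of $\gamma_j$ lands on $\Sigma$ for at most $Cr^d$ such displacements. By Lemma~\ref{lem:spread} and Markov's inequality, the $\sigma_j$ for which $K(\gamma_j)\ge\kappa$ have mass at most
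\[
\frac{Cnr^d\,m^{-8/3+o(1)}}{\kappa}\le\frac{nr^{d-2}N^{3\eps}}{\kappa}\le4N^{4\eps-\delta/2}.
\]
Here we used $nr^{d-2}\le n^{1-3(2-d)/4}=n^\phi$. By Proposition~\ref{prop:two} and~\eqref{eq:scale}, we also have $W_m(r)\le mN^{2\eps+2\sqrt\eps}$. Dividing by the number of decompositions, the mass of our walks is at most
\[
\frac{S(N)^2}{m^{p+1}}\Big(4mN^{6\eps+2\sqrt\eps-\delta/2}\Big)^p\le S(N)^2N^{-p\delta/4}
\]
for small $\eps$ and large $N$. Since $p$ is arbitrary, the theorem follows.
\end{proof}

In particular, a typical walk has no exceptional line.

\begin{cor}
For all $\delta,A>0$, the following holds for a uniformly random SAW of length $N$ with probability $1-O(N^{-A})$. Every straight line has at most $N^{1/4+\delta}$ vertices of the walk within distance 1, and in every direction some line has at least $N^{1/4-\delta}$.
\end{cor}

\begin{proof}
There are polynomially many strips of width 4 such that, within distance $N$ of the start, every strip of width 2 lies in one of them. Apply Theorem~\ref{thm:visits} to each, with $d=1$. For the second claim, Theorem~\ref{ext:mass} shows that with the required probability the walk is covered by $N^{3/4+\delta}$ strips of width 2 in any direction.
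\end{proof}

\section{Order of the phase transition}\label{sec:order}

Let $Z_n^*(\alpha)$ be the supremum of $Z_n(\alpha)$ over all starting mid-edges. Splitting a walk in two shows that $Z^*_{n+n'}(\alpha)\le Z_n^*(\alpha)Z_{n'}^*(\alpha)$. Hence
\begin{equation}\label{eq:sub}
f(\alpha)\le\frac1n\log Z_n^*(\alpha)\qquad\text{for every }n\ge1.
\end{equation}

\subsection{The upper bound}

Submultiplicativity turns Theorem~\ref{thm:visits} into a bound on an exponential moment.

\begin{prop}\label{prop:upper}
For each $\theta>\phi$ there is $b>0$ such that $Z_n^*(bn^{-\theta})\le4c_n$ for all $n\ge1$.
\end{prop}

\begin{proof}
Let $n_0$ be large, and put $b=1/n_0$ and $\alpha_n=bn^{-\theta}$. For $n\le n_0$ we have $\alpha_nK\le1$, so the claim holds. We proceed by induction for $n>n_0$.

Put $t=(3/2)^\theta>1$. Then $t\alpha_n\le\alpha_{\lceil n/2\rceil}\le\alpha_{\lfloor n/2\rfloor}$, and so
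\[
x^nZ_n^*(t\alpha_n)\le16\,x^nc_{\lfloor n/2\rfloor}c_{\lceil n/2\rceil}\le Cn^C,
\]
with $C$ independent of $b$. Let $\Delta_n$ be the supremum, over starting points, of the mass of walks of length $n$ with $K>n^\theta$. Applying H\"older's inequality to these walks gives
\[
x^nZ_n^*(\alpha_n)\le e\,x^nc_n+(Cn^C)^{1/t}\Delta_n^{1-1/t}.
\]
By Theorem~\ref{thm:visits}, we can choose $n_0$ so that the last term is at most $1\le x^nc_n$ for all $n>n_0$. Since $e+1<4$, the induction is complete.
\end{proof}

\subsection{The lower bound}

We steer a walk along $\Sigma$ through a chain of large hexagons, paying a polynomial factor in each.

\begin{lem}\label{lem:hex}
Fix $\eps>0$, and take a regular lattice hexagon of side $3L$, with $L$ odd and large. Choose two sides which are adjacent or opposite. The walks inside the hexagon which join their midpoints, and have length at least $L^{4/3-\eps}$, have mass at least $L^{-C}$.
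\end{lem}

\begin{proof}
By~\eqref{eq:triangle}, in a triangle of side $L$ there are walks of total mass at least $cL^{-5/4}$ from the midpoint of one side to a single mid-edge on a chosen second side. Follow one such walk by the reversed mirror image of another, reflected in the second side. This crosses a rhombus of side $L$ between the midpoints of two sides meeting at an obtuse corner. These crossings have mass at least $cL^{-5/2}$. With $3L$ in place of $L$, they join adjacent sides of the hexagon.

For opposite sides, measure horizontal distances in units of $L$ and vertical distances in units of $\sqrt3L/2$, and put the midpoint of the bottom side at $(0,0)$. The parallelogram with corners $(-\frac12,0)$, $(\frac32,0)$, $(2,1)$ and $(0,1)$ consists of two rhombi. Crossing them in turn leads from $(0,0)$ through $(\frac34,\frac12)$ to $(\frac32,1)$. The mirror image of the parallelogram in its top side leads on to $(0,2)$. Three repetitions of this pattern stay inside the hexagon and end at $(0,6)$, the midpoint of the top side.

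All these walks have diameter between $L$ and $6L$. Those shorter than $L^{4/3-\eps}$ are negligible, by Lemma~\ref{lem:reg} with $N=L$.
\end{proof}

\begin{prop}\label{prop:lower}
Fix $\eps>0$. For all large odd $L$, all $\alpha\ge L^{-4\phi/3+2\eps}$ and all $n\ge2$,
\[
\log\big(x^nZ_n^*(\alpha)\big)\ge nL^{-4/3}-C\log L.
\]
Moreover $f(\alpha)\ge\log\mu+L^{-4/3}$, for any fixed starting point.
\end{prop}

\begin{proof}
Tile the plane by lattice hexagons of side $3L$. Allow moves between neighbouring hexagons in three directions at $120^\circ$ to one another. Each of the other three moves is the sum of two allowed ones. Since $\Sigma$ is infinite and connected by chains, it contains a chain going to infinity. Following this chain by allowed moves and erasing loops, we obtain an infinite sequence of distinct hexagons, all within distance $CL$ of $\Sigma$. Successive moves differ by $0^\circ$ or $120^\circ$, so each hexagon is entered and left through opposite or adjacent sides.

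In each hexagon after the first, choose independently a crossing from Lemma~\ref{lem:hex}, with probability proportional to its weight. The crossings join up to form an infinite SAW. Its first $n$ vertices involve at most $nL^{-4/3+\eps}+1$ crossings, and the possible completions of the last crossing have mass at most $S(6L)$. So any given initial segment of length $n$ has probability at most
\begin{equation}\label{eq:entropy}
x^n\exp\big(C(nL^{-4/3+\eps}+1)\log L\big).
\end{equation}

Now translate the walk by a lattice vector of length at most $C'L$, where $C'$ is a large constant. There are $O(L^2)$ such vectors. Two consecutive vertices of the walk belong to different sublattices, and at least $cL^d$ points of $\Sigma$ lie within distance $C'L$ of both. Each of these points is a translate of one of the two vertices. So for some translation, the expected number of visits among the first $n$ vertices is at least $cnL^{d-2}$. By~\eqref{eq:entropy} and Jensen's inequality,
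\[
\log\big(x^nZ_n^*(\alpha)\big)\ge c\alpha nL^{d-2}-C(nL^{-4/3+\eps}+1)\log L.
\]
Since $d-2=4\phi/3-4/3$, we have $\alpha L^{d-2}\ge L^{-4/3+2\eps}$. This proves the first claim.

For the second claim, fix for each of the finitely many translations a lattice path from the prescribed starting point to the start of the translated walk. Follow this path until it first meets the walk, and then follow the walk. The path meets only finitely many hexagons, so at most $n_0$ initial vertices are changed, with $n_0$ independent of $n$. Apply this to initial segments of length $n+n_0$, and truncate the result to length $n$. This map has bounded multiplicity and changes $K$ by a bounded amount, so the exponential growth rate is unaffected.
\end{proof}

\subsection{The crossover exponent}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a penetrable surface of dimension $d\in[1,2)$ in the honeycomb lattice, and let $\phi=(3d-2)/4$.
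\begin{itemize}
\item[(i)] For $\alpha\le0$ we have $f(\alpha)=\log\mu$ and $\rho(\alpha)=0$. As $\alpha\downarrow0$,
\[
f(\alpha)-\log\mu=\alpha^{1/\phi+o(1)}\qquad\text{and}\qquad\rho(\alpha)=\alpha^{1/\phi-1+o(1)}.
\]
\item[(ii)] Fix $\delta>0$. As $n\to\infty$, the ratio $Z_n^*(\alpha_n)/c_n$ tends to $1$ if $0\le\alpha_n\le n^{-\phi-\delta}$, and to infinity if $\alpha_n\ge n^{-\phi+\delta}$.
\end{itemize}
\end{thm}

\begin{proof}
Fix $\theta>\phi$. For small $\alpha>0$ take $n=\lfloor(b/\alpha)^{1/\theta}\rfloor$. Proposition~\ref{prop:upper}, together with~\eqref{eq:poly} and~\eqref{eq:sub}, gives
\[
f(\alpha)-\log\mu\le\frac{\log(4x^nc_n)}{n}\le C\alpha^{1/\theta}\log(1/\alpha).
\]
In Proposition~\ref{prop:lower}, take $\eps$ small and let $L$ be the least odd integer with $\alpha\ge L^{-4\phi/3+2\eps}$. This gives
\[
f(\alpha)-\log\mu\ge L^{-4/3}\ge c\,\alpha^{1/(\phi-3\eps/2)}.
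\]
Since $\theta>\phi$ and $\eps>0$ are arbitrary, the formula for $f$ follows.

The function $\log Z_n$ is convex and non-decreasing. So for $\alpha>0$,
\[
\frac1\alpha\log\frac{Z_n(\alpha)}{c_n}\le\frac{\partial}{\partial\alpha}\log Z_n(\alpha)\le\frac1\alpha\log\frac{Z_n(2\alpha)}{c_n},
\]
which gives the formula for $\rho$. As $\rho$ is non-negative and non-decreasing, it vanishes for $\alpha\le0$. Jensen's inequality, with $\rho(0)=0$, then gives $f(\alpha)=\log\mu$ for $\alpha\le0$.

For (ii), suppose first that $0\le\alpha_n\le n^{-\phi-\delta}$. Walks with $K\le n^{\phi+\delta/2}$ have weight $e^{\alpha_nK}=1+o(1)$. The other walks contribute $o(c_n)$, by the Cauchy--Schwarz inequality, Theorem~\ref{thm:visits} and the bound $Z_n^*(2\alpha_n)\le4c_n$ from Proposition~\ref{prop:upper}.

For the remaining claim we may assume by monotonicity that $\delta<\phi$ and $\alpha_n=n^{-\phi+\delta}$. Choose $L$ as above, with $\eps<\delta/2$. Then $nL^{-4/3}$ is at least a positive power of $n$, and the claim follows from Proposition~\ref{prop:lower} and~\eqref{eq:poly}.
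\end{proof}

\section{Conclusion}

We have determined the crossover exponent for honeycomb SAWs at a penetrable surface. It depends only on the dimension of the surface and on the size exponent of the free walk, as scaling theory predicts. At a straight line the transition is of fourth order, in the sense that $f(\alpha)-\log\mu=\alpha^{4+o(1)}$. Our estimates do not decide whether the ratio of this excess free energy to $\alpha^4$ stays bounded.

The predicted value $\phi=1/2$ for an impenetrable surface is not proved here. That transition takes place at a positive attraction, so the critical walk is no longer the free walk, and its number of visits cannot be found by averaging over translations.

\appendix
\section*{Appendix}

We state here the results taken from the literature, in the notation of Section~\ref{sec:bridges}. The papers~\cite{Strip,Mass,Renewal} are preprints.

\begin{ext}[\cite{DCS}; Theorem 1.1 and Lemma 2.1 of~\cite{Strip}]\label{ext:strip}
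In a horizontal strip of $h$ rows of triangles, start at a port on the lower boundary. Let $A_h$ and $B_h$ be the masses of the non-empty walks in the strip which end on the lower and upper boundary respectively. Then
\[
\cos(3\pi/8)A_h+B_h=1\qquad\text{and}\qquad B_h\asymp h^{-1/4}.
\]
In an equilateral lattice triangle, start at a mid-edge on one side. Let $A^\triangle$ and $B^\triangle$ be the masses of the non-empty walks in the triangle which end on that side and on the other two sides respectively. Then
\[
\cos(3\pi/8)A^\triangle+\cos(\pi/8)B^\triangle=1.
\]
\end{ext}

Both identities are cases of the boundary identity for the parafermionic observable of~\cite{DCS}.

\begin{ext}[Section 2 of~\cite{Renewal}]\label{ext:renewal}
The upward irreducible bridges from a given port have total mass $1$. Under the resulting probability law,
\[
\E[1-e^{-tH}]\asymp t^{3/4}\quad\text{as }t\downarrow0,\qquad\Prob(D>u)\le Cu^{-3/4}\quad\text{for }u\ge1.
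\]
\end{ext}

\begin{ext}[Theorem 1.1, Corollary 1.2 and Proposition 3.1 of~\cite{Mass}]\label{ext:mass}
For all $\delta,A>0$, a uniformly random SAW $\omega$ of length $n$ satisfies
\[
n^{3/4-\delta}\le\spn\omega\le\diam\omega\le n^{3/4+\delta}
\]
with probability $1-O(n^{-A})$. Moreover, the walks of arbitrary length from a given point which stay in a box of side $r$ have total mass at most $C(1+r)^C$.
\end{ext}

In~\cite{Mass} this is stated for walks between vertices. Adding a half-edge at each end changes masses by bounded factors and diameters by a bounded amount, so the two forms are equivalent.

\end{document}
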